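\documentclass{amsart}

\usepackage{mathtools,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.35in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\colim}{colim}
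\DeclareMathOperator*{\hocolim}{hocolim}

\title{The stable homology of spaces of surfaces in a 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}We compute the homology of the space of smooth surfaces isotopic to a given one in a closed oriented $4$-manifold, in the limit under connected sum with unknotted tori, and give an application to exotically knotted surfaces.\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} Fix a closed connected oriented smooth $4$-manifold $X$ and a ball $B \cong D^4$ in it.

\begin{definition}The \emph{space of surfaces} $\cE(X)$ consists of the closed connected oriented smooth surfaces $\Sigma \subset X$ which meet $B$ in the standard oriented disk $D^2$. It is topologized as a subspace of $\bigsqcup_g \mr{Emb}(\Sigma_g,X)/\mr{Diff}^+(\Sigma_g)$.\end{definition}

\begin{notation}We write $\cE(X)_\Sigma$ for the path component of $\Sigma$, and similarly for other spaces. Homology has integer coefficients.\end{notation}

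Push $X \setminus B$ into itself along a collar, and fill the collar with the connected sum of the standard annulus and an unknotted torus. This defines a stabilization map
\[\sigma \colon \cE(X) \lra \cE(X).\]
We will compute $\colim_g H_*(\cE(X)_{\sigma^g\Sigma})$ for every $X$ and every $\Sigma$.

The answer has to involve the knot group, because $\sigma$ does not change it. Take a base point on a meridian in $\partial B$. Let $G_\Sigma = \pi_1(X \setminus \Sigma)$, let $H_\Sigma \subset G_\Sigma$ be the image of the fundamental group of the normal circle bundle, and let $\mu_\Sigma \in H_\Sigma$ be the meridian.

\begin{definition}A \emph{peripheral system} $\Pi = (G,H,\mu)$ consists of a countable group $G$, a subgroup $H$, and an element $\mu$ of the center of $H$. A \emph{$\Pi$-surface} is a $\Sigma \in \cE(X)$ with a surjective homomorphism $\rho \colon G_\Sigma \to G$ such that $\rho(\mu_\Sigma) = \mu$ and $\rho^{-1}(H) = H_\Sigma$. The $\Pi$-surfaces form a covering space $\cE_\Pi(X)$ of a union of path components of $\cE(X)$.\end{definition}

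Every surface is a $\Pi$-surface for its own peripheral system. Since $\mu$ is central, $BH$ has a model with a free $S^1$-action whose orbits represent $\mu$. For a $4$-dimensional real vector space $V$, let $\mr{St}(V)$ be the $S^1$-space of injective real linear maps $\bC \to V$, and set
\begin{align*}Y_\Pi &\coloneqq \hocolim\big(BG \longleftarrow BH \lra BH/S^1\big),\\
Y_\Pi(V) &\coloneqq \hocolim\big(BG \longleftarrow BH \times \mr{St}(V) \lra BH \times_{S^1} \mr{St}(V)\big).\end{align*}
Let $\Gamma_\Pi(X)$ be the space of sections, standard over $B$, of the bundle over $X$ with fibers $Y_\Pi(T_xX)$. In Section \ref{sec.stable} we associate to each $\Pi$-surface a \emph{classifying map} $X \to Y_\Pi$, and refine this to a \emph{scanning map} $\cE_\Pi(X) \to \Gamma_\Pi(X)$. Stabilization extends to a homotopy equivalence of $\Gamma_\Pi(X)$.

\begin{theorem}\label{thm.main} Let $\Pi$ be a peripheral system and $\Sigma$ a $\Pi$-surface in $X$.
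\begin{enumerate}[(i)]
\item The scanning map induces an isomorphism
\[\colim_{g \to \infty} H_*(\cE_\Pi(X)_{\sigma^g\Sigma}) \lra H_*(\Gamma_\Pi(X)_\Sigma).\]
\item The classifying map of a second $\Pi$-surface $\Sigma'$ is homotopic rel $B$ to that of $\Sigma$ if and only if $\sigma^g\Sigma$ and $\sigma^{g'}\Sigma'$ lie in the same path component of $\cE_\Pi(X)$ for some $g$ and $g'$.
\end{enumerate}\end{theorem}

\begin{remark}The closest earlier result is due to Cantero Mor\'an and Randal-Williams \cite{crw}. Generalizing the Madsen--Weiss theorem \cite{mw}, they proved that scanning computes the homology of the space of genus $g$ surfaces in degrees $\leq \frac{2g-2}{3}$, if the ambient manifold is simply-connected of dimension at least $5$. In codimension two, Kupers proved homological stability for unlinked circles in a $3$-manifold and showed that scanning does not compute their stable homology \cite{kupersunlinked}. Theorem \ref{thm.main} treats the next case of codimension two. Unlike these two results it only concerns the colimit: we do not obtain a stable range.\end{remark}

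We give four corollaries. For the trivial peripheral system, $Y_\Pi(V)$ is the Thom space of oriented affine planes in $V$ and the scanning map is the usual one. Thus the identification of the stable homology in \cite{crw} extends to smooth $4$-manifolds as follows.

\begin{corollary}\label{cor.thom} If $H_\Sigma = G_\Sigma$, then $\colim_g H_*(\cE(X)_{\sigma^g \Sigma})$ is the homology of a path component of the space of based sections of the bundle over $X$ with fibers $\mr{Thom}(\gamma^\perp \to \mr{Gr}_2^+(T_xX))$.\end{corollary}

For simply-connected $X$ the hypothesis says that the knot group is cyclic. The second corollary makes the answer explicit in the basic example.

\begin{corollary}\label{cor.unknot} The stable homology of the spaces of unknotted surfaces in $S^4$ is that of
\[\Omega^4_0(S^4 \vee S^5 \vee S^7).\]
In particular, the stable $H_1$ is $\bZ \oplus \bZ/2\bZ$ and the stable Betti numbers grow exponentially.\end{corollary}

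The other two corollaries apply to arbitrary surfaces, and are proven in Section \ref{sec.applications}.

\begin{corollary}\label{cor.all} Let $\Sigma \in \cE(X)$ have peripheral system $\Pi$, and let $A$ be the group of those automorphisms of $\Pi$ which preserve the homotopy class rel $B$ of its classifying map. Then
\[\colim_{g \to \infty} H_*(\cE(X)_{\sigma^g\Sigma}) \cong H_*(\Gamma_\Pi(X)_\Sigma \hq A).\]\end{corollary}

\begin{corollary}\label{cor.exotic} The groups in Corollary \ref{cor.all} depend only on the oriented homeomorphism type of $(X,\Sigma)$. If $\Sigma,\Sigma' \in \cE(X)$ are topologically ambient isotopic as oriented surfaces, then $\sigma^g\Sigma$ and $\sigma^g\Sigma'$ are smoothly isotopic for some $g$.\end{corollary}

\begin{remark}Extending work of Hosokawa and Kawauchi \cite{hk}, Baykur and Sunukjian proved that homologous surfaces become isotopic after attaching possibly knotted tubes, and that unknotted tubes suffice in favorable cases such as that of cyclic knot groups \cite{bs}. Corollary \ref{cor.exotic} makes no assumption on $\pi_1(X)$ or on the knot group. The space $Y_\Pi$ is a relative of the rack space of Fenn, Rourke and Sanderson \cite{frs}.\end{remark}

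\begin{remark}As in \cite{mw,egm}, we allow surfaces to acquire Morse singularities, apply an $h$-principle, and then remove the singularities. Those papers use Harer stability for the last step. We replace it by Proposition \ref{prop.tube}, which is modeled on the stable homological stability theorem of Galatius and Randal-Williams \cite{grw2}, together with an induction over the homological degree.\end{remark}

\section{The stable homology}\label{sec.stable} In this section we construct the scanning map and reduce Theorem \ref{thm.main} to a statement about maps transverse to a submanifold.

\subsection{The scanning map} The Lie group $\hat{H} = (H \times \bR)/\langle(\mu,-1)\rangle$ is an extension of $S^1$ by $H$. Our model for $BH$ is the free $S^1$-space $E\hat{H}/H$, and our model for $BG$ is the double mapping cylinder of $E\hat{H}/H \leftarrow (E\hat{H} \times EG)/H \to EG/G$. The group $\mr{Aut}(\Pi)$ acts on these, fixing the $S^1$-orbit of the base point pointwise.

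A \emph{classifying map} for a $\Pi$-surface $(\Sigma,\rho)$ consists of a tubular neighborhood $N$ of $\Sigma$, an $S^1$-equivariant map $\kappa \colon \partial N \to BH$, and an extension $\kappa \colon X \setminus \mr{int}(N) \to BG$ inducing $\rho$. In $B$ we require $N$ to be standard and $\kappa$ to be the angular coordinate, with values in the orbit of the base point. As $N$ is the mapping cylinder of $\partial N \to \Sigma$, these assemble to a map $\kappa \colon X \to Y_\Pi$.

\begin{lemma}\label{lem.classifying} The space of classifying maps for $(\Sigma,\rho)$ is weakly contractible.\end{lemma}

\begin{proof}The choice of $N$ is contractible. An equivariant map $\partial N \to BH$ is a based section of a bundle over $\Sigma$ with aspherical fiber $BH$. These form a homotopy discrete space, whose components are the homomorphisms $\pi_1(\partial N) \to H$ sending the fiber to $\mu$. Since $BG$ is aspherical, the extensions inducing $\rho$ form a weakly contractible space.\end{proof}

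A unit normal vector $v \in \partial N$ determines a frame $(v,iv)$ of the normal disk at each point of the radius through $v$. Recording this frame along with $\kappa(v)$ lifts $\kappa$ to an element of $\Gamma_\Pi(X)$. This is the scanning map, and it is $\mr{Aut}(\Pi)$-equivariant.

\begin{proof}[Proof of Corollary \ref{cor.unknot}] An unknotted surface is a $\Pi$-surface for $\Pi = (\bZ,\bZ,1)$ in a unique way. Here $BH \simeq BG \simeq S^1$, so $Y_\Pi(\bR^4)$ is the join
\[S^1 \ast \mr{St}(\bR^4) \simeq S^1 \ast (S^2 \times S^3) \simeq S^4 \vee S^5 \vee S^7,\]
and $\Gamma_\Pi(S^4)$ is its $4$-fold loop space. Now apply Theorem \ref{thm.main}. The group $\pi_5$ of this wedge is $\bZ \oplus \bZ/2\bZ$. If $L$ is the free graded Lie algebra over $\bQ$ on generators of degrees $3$, $4$ and $6$, then the rational homology of $\Omega^4_0$ of the wedge is free graded-commutative, with generators $L_{j+3}$ in each degree $j \geq 1$.\end{proof}

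\subsection{Transverse maps} The induction will require manifolds with arbitrary boundary.

\begin{definition}A \emph{target} is a connected manifold $Y$ with a connected, properly embedded, co-oriented submanifold $Z$ of codimension two, such that $\pi_2(E,S) = 0$. Here $E = Y \setminus Z$, and $S$ is the unit circle bundle of a tubular neighborhood $\nu$ of $Z$.\end{definition}

We fix a target. A point $s \in S$ identifies the fiber of $\nu$ containing it with $\bC$, and we denote this fiber by $\bC_s \subset Y$.

\begin{definition}A \emph{datum} $\bM = (M,b,c,\phi)$ consists of a compact connected oriented $4$-manifold $M$, a map $b \colon \partial M \to Y$ transverse to $Z$, a component $c$ of the link $b^{-1}(Z)$, and a homotopy class $\phi$ of maps $M \to Y$ extending $b$. All such maps are taken to be constant in the collar direction near $\partial M$.\end{definition}

Take a base point in $\partial M$ next to $c$. Using its image as a base point, put $G = \pi_1(E)$ and let $H \subset G$ be the image of $\pi_1(\nu \setminus Z)$. A map $f \in \phi$ transverse to $Z$ has an oriented \emph{zero set} $\Sigma_f = f^{-1}(Z)$. Let $G_f = \pi_1(M \setminus \Sigma_f)$, and let $H_f \subset G_f$ be the peripheral subgroup of the component of $\Sigma_f$ containing $c$.

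\begin{definition}We call $f$ \emph{full} if $f_* \colon G_f \to G$ is surjective. We call it \emph{taut} if moreover $\Sigma_f$ is connected and $f_*^{-1}(H) = H_f$. Let $\cT(\bM)$ be the space of taut maps in $\phi$.

Let $\Gamma(\bM)$ be the space of pairs $(f,\alpha)$ of a map $f \in \phi$ and a bundle map $\alpha \colon TM \to f^*TY$, equal to $df$ near $\partial M$, such that $\alpha$ is transverse to $Z$ at each point of $f^{-1}(Z)$. We regard $\cT(\bM)$ as a subspace of $\Gamma(\bM)$ using $f \mapsto (f,df)$.\end{definition}

Being full or taut does not depend on $c$. We will use the following consequence of the uniqueness of tubular neighborhoods.
\begin{itemize}
\item[($\ast$)] Up to homotopy, a transverse map with a given oriented zero set is the same as an equivariant map from its normal circle bundle to $S$, together with an extension to a map from its exterior to $E$. This also holds for germs along a subcomplex. A homotopy of such germs extends to a homotopy of maps with the same zero set, supported near that subcomplex.
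\end{itemize}

\subsection{Births and tubes} For a function $u(x_1,x_2,x_3)$, let $\hat{u} \colon \bR^4 \to \bC$ be given by $\hat{u} = x_4+iu$. A compactly supported change of $u$, cut off in the $x_4$-direction, gives a compactly supported change of $\hat{u}$. We use this to define two moves on a transverse map $f$.

A \emph{birth} starts from a point $p \notin \Sigma_f$ and a path in $E$ from $f(p)$ to a point $s \in S$. Use the path to deform $f$ near $p$ to the map $\hat{u}$ with $u=1$ and values in $\bC_s$. Then change $u$ so that it vanishes on a small sphere. This adds a free generator to $G_f$, and by choosing the path we can make its image any conjugate of the meridian in $G$.

A \emph{cord} is an embedded arc which meets $\Sigma_f$ exactly in its endpoints, and is not tangent to it there. Its image under $f$ gives a path in $E$ with endpoints in $S$. The cord is \emph{admissible} if this path is null-homotopic through such paths. In that case pick a chart around the cord in which it is the segment $[-1,1]$ of the $x_3$-axis, and in which $\Sigma_f$ is the co-oriented zero set of $\hat{u}$ for $u = 1-x_3^2$. By ($\ast$), a null-homotopy lets us deform $f$ near the cord to $\hat{u}$, with values in some $\bC_s$. Then change $u$ so that the two sheets of its zero set are joined by a thin tube around the cord. We call this \emph{attaching a tube}.

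Both moves are realized by a path of maps, supported near the point or cord, which fails to be transverse at a single time and place. There it has the form $\hat{q}$ for a non-degenerate quadratic form $q$. This is definite for a birth and indefinite for a tube.

\begin{lemma}\label{lem.tubes} For a given admissible cord, the choices made in attaching a tube form a path-connected space. Attaching a tube preserves being full and being taut.\end{lemma}

\begin{proof}Up to homotopy, a chart is a path in $SO(3)$ with endpoints in prescribed cosets of $SO(2)$. These form a path-connected space because $\pi_1(S^2) = 0$. The null-homotopies do so because $\pi_2(E,S) = 0$.

By van Kampen's theorem, attaching a tube replaces $G_f$ by the quotient which identifies the meridians at the two ends of the cord, see \cite{boyle}. So full maps stay full. If $\Sigma_f$ is connected, a cord is represented by an element $\gamma \in G_f$, well-defined in $H_f \backslash G_f/H_f$. The new relation says that $\gamma$ commutes with the meridian, and the new peripheral subgroup is generated by $H_f$ and $\gamma$. The cord is admissible if and only if $f_*(\gamma) \in H$. For taut $f$ this means $\gamma \in H_f$, so neither group changes.\end{proof}

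Let $a \subset \partial M$ be an admissible arc with endpoints on the link $b^{-1}(Z)$. Add an outer collar to $M$, attach a tube along a copy of $a$ in this collar, and identify the enlarged manifold with $M$. This defines a self-map $\tau_a$ of the pair $(\Gamma(\bM),\cT(\bM))$, which we can take to be supported near $a$. If $a$ is a small trivial arc on a component $c'$ of the link we write $\sigma_{c'}$ for $\tau_a$, and we put $\sigma = \sigma_c$. There are homotopies of maps of pairs
\begin{equation}\label{eqn.relations} \tau_a\tau_{a'} \simeq \tau_{a'}\tau_a, \qquad\qquad \tau_a\tau_a \simeq \sigma_{c'}\tau_a \quad \text{if $a$ has an endpoint on $c'$}.\end{equation}
For the first, make the arcs disjoint. For the second, slide one end of the second cord along the first tube until that cord is small and trivial.

\begin{theorem}\label{thm.maps} If $\phi$ contains a taut map, then $H_*(\Gamma(\bM),\cT(\bM))[\sigma^{-1}] = 0$.\end{theorem}

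\subsection{Reduction to transverse maps} Let $J \to M$ be the bundle of $1$-jets of maps to $Y$, and $\Delta \subset J$ the set of jets which are not transverse to $Z$. Then $\Gamma(\bM)$ is a union of path components of a space of sections of $J \setminus \Delta$. In each fiber, the jets of corank one form a connected submanifold $\Delta^1$ of codimension $5$, and the rest of $\Delta$ has codimension $10$.

\begin{lemma}\label{lem.components} Each $\tau_a$ is a homotopy equivalence of $\Gamma(\bM)$. There is a locally constant function $\chi \colon \Gamma(\bM) \to \bZ$ with $\chi \circ \sigma = \chi-2$. If $\phi$ is surjective on $\pi_1$, then the powers of $\sigma$ act transitively on $\pi_0(\Gamma(\bM))$.\end{lemma}

\begin{proof}Gluing on a fixed section over a collar is an equivalence of section spaces. To define $\chi(f,\alpha)$, perturb $f$ to be transverse and take the Euler number, relative to the boundary, of the oriented plane bundle $\alpha^{-1}(TZ)$ over $\Sigma_f$. This is a homotopy invariant, and for $\alpha = df$ it is the Euler characteristic of $\Sigma_f$.

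The homotopy fiber $F$ of $J_x \setminus \Delta \to Y$ is $3$-connected, and $\pi_4(F)$ is generated by the $\pi_1(Y)$-translates of a linking sphere of $\Delta^1$. Lifts of a given map in $\phi$ are therefore permuted transitively by $H^4(M,\partial M;\pi_4(F)) \cong H_0(M;\pi_4(F))$. If $\phi$ is surjective on $\pi_1$, this group is generated by the linking sphere. As attaching a tube crosses $\Delta^1$ once, $\sigma$ acts by a generator.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}, assuming Theorem \ref{thm.maps}] We approximate $Y_\Pi$ by targets. Take $n$ large. Since $G$ is countable, there is an $n$-connected map $Z \to BH/S^1$ from an open subset of a Euclidean space. Let $S \to Z$ be the induced circle bundle. After multiplying $Z$ by a Euclidean space, attach countably many handles to the boundary of the disk bundle and take the interior. This gives a manifold $Y \supset Z$ for which $S \to BH$ extends to an $n$-connected map $E \to BG$. Then $\pi_2(E,S) = 0$, because $\pi_2(E) = 0$ and $H \to G$ is injective.

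Let $M = X \setminus \mr{int}(B)$, and let $b \colon S^3 \to \bC_s$ be the standard map whose zero set is the unknot $\partial D^2$. Sending $f$ to $(\Sigma_f \cup D^2,f_*)$ defines a map $\bigsqcup_\phi \cT(\bM) \to \cE_\Pi(X)$. By ($\ast$) and Lemma \ref{lem.classifying}, its connectivity tends to infinity with $n$.

The space $J_x \setminus \Delta$ is the union of two open sets: the jets with value in $E$, and the jets with value in $\nu$ which surject onto the fiber direction. These are equivalent to $E$ and $S \times_{S^1} \mr{St}(T_xM)$, and their intersection is equivalent to $S \times \mr{St}(T_xM)$. This gives a map $\bigsqcup_\phi \Gamma(\bM) \to \Gamma_\Pi(X)$ whose connectivity tends to infinity with $n$, and under which $f \mapsto (f,df)$ corresponds to scanning.

Restricting Theorem \ref{thm.maps} to a path component now gives (i). In degree zero, together with Lemma \ref{lem.components}, it shows that $\Pi$-surfaces with homotopic classifying maps are stably isotopic. The converse in (ii) holds because attaching a tube is a homotopy of maps.\end{proof}

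\section{Simplicial techniques} We regard all spaces of maps as sheaves on the category of smooth manifolds, as in \cite{mw,kupershp}. Thus they are studied through smooth families. Every class in their absolute or relative homotopy or homology groups is carried by a family over a compact manifold $P$. We need two lemmas about such families.

\subsection{Making disjoint choices} Suppose we are given a set $V$, an open subset $U_v \subset P$ for each $v \in V$, and an open subset $U_{vv'} = U_{v'v} \subset U_v \cap U_{v'}$ for each $v \neq v'$. For $p \in P$, let $K_p$ be the flag complex whose vertices are the $v$ with $p \in U_v$ and whose edges are the pairs with $p \in U_{vv'}$. In our applications $v$ is a family of submanifolds over $U_v$, and $U_{vv'}$ is the set where two of these are disjoint.

\begin{lemma}\label{lem.choices} Suppose each $K_p$ is contractible. Then there are finitely many $v \in V$ and smooth functions $w_v \colon P \to [0,1]$ with $\mr{supp}(w_v) \subset U_v$ and $\mr{supp}(w_v) \cap \mr{supp}(w_{v'}) \subset U_{vv'}$, such that the interiors of the sets $w_v^{-1}(1)$ cover $P$.\end{lemma}

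\begin{proof}Order $V$. The $K_p$ are the fibers of a semisimplicial space which is levelwise open in the product of $P$ with a semisimplicial set. Its realization maps to $P$ by a Serre microfibration, by Proposition 2.8 of \cite{grw1}. A microfibration with contractible fibers is a Serre fibration and a weak equivalence, by Lemma 2.2 of \cite{weiss}, so there is a section. By compactness only finitely many of its barycentric coordinates $\lambda_v$ are non-zero, say $N$. Take $w_v$ supported in $\{\lambda_v>0\}$ and equal to $1$ on $\{\lambda_v \geq \frac{1}{2N}\}$.\end{proof}

The hypothesis holds if for every finite set of vertices of $K_p$, possibly empty, there is a vertex adjacent to all of them. We call this the \emph{cone criterion}.

\subsection{Products of differences} The second lemma is a form of the Lusternik--Schnirelmann argument for the vanishing of cup products.

\begin{lemma}\label{lem.product} Let $P$ be triangulated and covered by subcomplexes $P_1,\ldots,P_N$, and set
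\[W = \{(p,t) \in P \times [0,1]^N \mid \text{$t_v \in \{0,1\}$ whenever $p \notin P_v$}\}.\]
For each $x \in H_*(P)$, the class $x \times ([0]-[1])^{\times N} \in H_*(P \times \{0,1\}^N)$ maps to zero in $H_*(W)$.\end{lemma}

\begin{proof}Consider the cellular chains $\delta \otimes e_1 \otimes \cdots \otimes e_N$, where $\delta$ is a simplex of $P$ and $e_v$ is either $[0]-[1]$ or, provided $\delta \subset P_v$, the $1$-cell $[0,1]$. They span a subcomplex of $C_*(W)$ containing a representative of the class. Filter it by the dimension of $\delta$. The summand of the associated graded belonging to $\delta$ is a tensor product with an acyclic factor, since $\delta$ lies in some $P_v$. Hence the subcomplex is acyclic.\end{proof}

\section{A complex of disks} For a single taut map, attaching a tube is the same as stabilizing. The main result of this section is that this remains true on stable homology.

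\begin{proposition}\label{prop.tube} Let $a \subset \partial M$ be an admissible arc from $c$ to a component $c'$ of $b^{-1}(Z)$. Then $\tau_a = \sigma_c = \sigma_{c'}$ on $H_*(\Gamma(\bM),\cT(\bM))[\sigma_c^{-1}]$.\end{proposition}

\subsection{Bridges} Thicken $a$ to a band of parallel arcs $a_t$, $t \in (0,1)$, whose two sides lie on $b^{-1}(Z)$ and are oppositely oriented. Take the support of $\sigma$ to be disjoint from the band.

\begin{definition}A \emph{bridge} for $f$ in \emph{slot} $t$ is an embedded half-disk $D \subset M$ whose boundary consists of $a_t$ and an arc $D \cap \Sigma_f$, called its \emph{edge}. We require that (i) $D$ is a product near $\partial M$, (ii) $D$ is not tangent to $\Sigma_f$ along its edge, and (iii) $D$ is \emph{framed}: it has a nowhere vanishing normal vector field which equals $\partial/\partial t$ near $\partial M$ and is tangent to $\Sigma_f$ along the edge.\end{definition}

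Pushing a bridge along this vector field, in either direction, gives a disjoint \emph{parallel copy} in a nearby slot. Extending it as a product over the new collar turns a bridge for $f$ into one for $\sigma f$.

Given a finite collection of bridges $D_v$, a \emph{replacement} exchanges one $D_v$ for a bridge which is disjoint from $D_v$ and from each $D_{v'}$ that was disjoint from $D_v$. The next lemma adapts Hatcher's surgery procedure \cite{hatcher}, which is applied to disks in a $3$-manifold in \cite{kupersunlinked}. The surgeries use a new torus.

\begin{lemma}\label{lem.bridges} Let $f$ be taut and let $D_v$ be finitely many bridges for $f$. Then there is a bridge $D_0$ for $\sigma f$, and a finite sequence of replacements among bridges for $\sigma f$ which makes every $D_v$ disjoint from $D_0$.\end{lemma}

\begin{proof}Pick an unused slot $t_0$. In the new collar attach a tube along a copy of $a_{t_0}$, inside the product of the band with the collar. The strip in slot $t_0$ between the outer boundary and this tube is a bridge $D_0$. A cocore of the tube is a disk $D^*$ with boundary on the surface, framed in the same sense. These two disks meet in a single point. There their boundaries cross, and they leave the surface in opposite normal directions.

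Since $f$ is taut, the cord we used represents the trivial double coset in $H_f \backslash G_f/H_f$. So it is homotopic through cords to the small cord defining $\sigma$, and by general position it is isotopic to it. By Lemma \ref{lem.tubes} and isotopy extension, an ambient isotopy rel boundary carries the tubed surface to $\Sigma \coloneqq \Sigma_{\sigma f}$, and $D^*$ to a cocore of the small tube. We keep the names $D_0$ and $D^*$ for their images. Now $D_0$ is a bridge for $\sigma f$, and $D^*$ is disjoint from all $D_v$.

Put $D_0$ in general position. Its edge then crosses the edge of each $D_v$ in finitely many points, where the two disks leave $\Sigma$ in different normal directions. Their interiors meet transversely in finitely many points.

\medskip

\textbf{Step 1: removing crossings of edges.} Travel along the edge of $D_0$, starting from $\partial D^*$, until first reaching a crossing, say with $D_v$. Take parallel copies $D'$ of $D^*$ and $D'_v$ of $D_v$, pushed towards each other along this route. Let $\gamma$ be the part of the route between them.

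Choose a normal vector field to $\Sigma$ along $\gamma$ which at the two ends points into $D'$ and $D'_v$, and which nowhere points into $D_0$. This is possible because a circle minus a point is connected. It gives a thin one-sided collar on a neighborhood of $\gamma$ in $\Sigma$, meeting $D_0$ only in its edge. Together with the thickenings of $D'$ and $D'_v$ along their framings, this collar forms a $3$-dimensional submanifold. In it we form the band sum of $D'_v$ and $D'$: remove a small half-disk from each at the end of $\gamma$, and join them by a half-tube arching over $\gamma$.

The result is framed by its normal vector in this $3$-manifold, so it is a bridge. Its edge crosses that of $D_0$ once less than the edge of $D_v$ did. It is disjoint from $D^*$. Since $\gamma$ contained no other crossings, it is a replacement for $D_v$. Repeating this removes all crossings.

\medskip

\textbf{Step 2: removing interior intersections.} Restrict a small normal circle bundle of $\Sigma$ to $\partial D^*$. This is a torus which meets $D_0$ in one point and $D^*$ in a longitude avoiding that point. As $D^*$ is framed, we can compress the torus along $D^*$. We get an embedded sphere $R$ with trivial normal bundle which meets $D_0$ transversely in one point. It is disjoint from $\Sigma$, and from all $D_v$ because it lies close to $D^*$.

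Suppose that $D_v$ meets $D_0$. Take parallel copies $D'_v$ of $D_v$ and $R'$ of $R$. Join a point of $D'_v \cap D_0$ to $R' \cap D_0$ by an arc in the interior of $D_0$ avoiding all other intersection points. Then tube $D'_v$ to $R'$ using the normal circle bundle of $D_0$ over this arc, as in \cite{norman}. The result is embedded and disjoint from $R$. It is framed, because $R'$ has trivial normal bundle and is disjoint from $D_v$. So it is a replacement for $D_v$, and it meets $D_0$ in one point less. Repeating this finishes the proof.\end{proof}

\subsection{The proof of Proposition \ref{prop.tube}} Write $\tau = \tau_a$. Let $f_p$, $p \in P$, be a compact family of taut maps carrying a class $x \in H_*(\cT(\bM))$. We apply Lemma \ref{lem.choices}. An element of $V$ is an integer $m \geq 0$, a contractible open set $U \subset P$, a slot, and a smooth family of bridges in this slot for $\sigma^m f_p$, $p \in U$. Disjointness is tested in a common stabilization.

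By isotopy extension, every bridge for $\sigma^m f_p$ belongs to a vertex of $K_p$. Apply Lemma \ref{lem.bridges} to the bridges of a finite subcomplex of $K_p$. Each replacement changes its inclusion to a contiguous simplicial map, and the last map lands in the star of a vertex. Hence $K_p$ is contractible.

Thus for some $m$ we can cover $P$ by subcomplexes $P_1,\ldots,P_N$, with a family of bridges $D_v$ for $\sigma^m f_p$ over each $P_v$, such that these are disjoint over intersections. Add one more collar and extend the bridges over it. In this collar, the slot of $D_v$ contains a cord defining $\tau$, and a small trivial cord next to $c$ defining $\sigma$. Over $P_v$, sliding across $D_v$ is an isotopy from the first cord to the second. The family $D_v$ is defined over a contractible set, so Lemma \ref{lem.tubes} lets us attach tubes continuously along this isotopy. This gives a homotopy over $P_v$ from $\tau$ to $\sigma$, supported arbitrarily close to $D_v$.

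Sets $P_v$ which share a slot are disjoint, and we merge them. Now all these modifications have disjoint supports, so together they define a map $W \to \cT(\bM)$. Lemma \ref{lem.product} gives
\[(\tau-\sigma)^N\sigma^m x = 0.\]
As $\tau$ and $\sigma$ commute, $\tau$ is therefore invertible on $H_*(\cT(\bM))[\sigma^{-1}]$. It is invertible on $H_*(\Gamma(\bM))$ by Lemma \ref{lem.components}, and hence on the localized relative homology by the five lemma. We may thus cancel $\tau$ from the relations $\tau\tau = \sigma_c\tau = \sigma_{c'}\tau$ of \eqref{eqn.relations}. \qed

\section{The resolution} We next enlarge $\cT(\bM)$ and $\Gamma(\bM)$ by allowing singularities, and compare the resulting spaces.

\subsection{Singular maps} A point $x \in f^{-1}(Z)$ is a \emph{Morse singularity} of $f$ if the derivative of $f$ normal to $Z$ has rank one at $x$, and the Hessian on its $3$-dimensional kernel, with values in its cokernel, is non-degenerate. It is \emph{definite} or \emph{indefinite} according to this Hessian.

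By the Morse lemma with parameters, such a germ can be deformed to $\hat{q}$ for $q = x_1^2+x_2^2 \pm x_3^2$, with values in any given fiber $\bC_s$. It has two resolutions. Replacing $q$ by $q+\epsilon$ erases the singular point or separates the two sheets through it. Replacing $q$ by $q-\epsilon$ differs from this by a birth or a tube. If $f$ is transverse apart from Morse singularities, let $f^\circ$ be obtained by using the first resolution at each of them. We call $f$ full or taut if $f^\circ$ is.

\begin{definition}We suppress $\bM$ from the notation.
\begin{itemize}
\item Let $\Gamma''$ be the space of pairs $(f,\alpha)$ as in the definition of $\Gamma$, except that $\alpha$ may fail to be transverse at a point $x$ if $\alpha = df$ near $x$ and $x$ is a Morse singularity. In a family over $P$, we ask that $\alpha = df$ on a neighborhood in $P \times M$.
\item Let $\cM'' \subset \Gamma''$ be the subspace where $\alpha = df$ everywhere, and $\cF'' \subset \cM''$ the subspace of full maps.
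\item Let $\Gamma' \subset \Gamma''$ and $\cF' \subset \cF''$ be the subspaces without definite singularities, and $\cT' \subset \cF'$ the subspace of taut maps.
\end{itemize}\end{definition}

Births and tubes preserve full maps and tubes preserve taut maps, so $\cF'' \subset \cM''$ and $\cT' \subset \cF'$ are open.

\subsection{An $h$-principle} We use Theorem A(i) of \cite{kupershp}, which generalizes a theorem of Vassiliev \cite{vassiliev}.

\begin{theorem}[Kupers]\label{thm.kupers} Let $\Psi$ be a microflexible diffeomorphism-invariant sheaf of spaces on $n$-manifolds. Suppose that the germs of $\Psi$ along $S^{n-1}$, with morphism sets $\pi_0(\Psi(S^{n-1} \times [1,2] \ \mr{rel}\ b_0 \sqcup b_1))$, form a groupoid. Then for every $n$-manifold $M$ and boundary condition $b$, the germ map from $\Psi(M \ \mr{rel}\ b)$ to the corresponding space of sections of a bundle with fiber $\Psi(\bR^n)$ is a homology equivalence.\end{theorem}

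\begin{proposition}\label{prop.hprinciple} The inclusion $\cM'' \hookrightarrow \Gamma''$ is a homology equivalence.\end{proposition}

\begin{proof}If we omit the choice of $\phi$, both spaces are values of invariant sheaves on $4$-manifolds. It suffices to show that both satisfy the hypotheses of Theorem \ref{thm.kupers}, and that the inclusion is a weak equivalence on $\bR^4$. Write $\beta = \alpha-df$.

For microflexibility, cut off a homotopy $(f_t,\beta_t)$ given near a compact set by replacing $t$ with $t\lambda(x)$, for a bump function $\lambda$. For small $t$ the result is $C^2$-close to the initial family. Its singular points thus stay in the region where $\beta$ vanishes, and they stay Morse. The condition $\beta = 0$ is preserved as well.

We claim that for both sheaves the morphism sets are the sets of homotopy classes rel boundary of maps $S^3 \times [1,2] \to Y$. These form a groupoid. For $\cM''$ the claim follows from jet transversality, as a generic path of maps has only Morse singularities on its zero sets. For $\Gamma''$, a generic extension of the boundary germs has no further singular points, since $\Delta$ has codimension $5$. So every homotopy class occurs. Given two elements in the same class, resolve their singularities outside a thin collar and join them by a generic path of sections of $J$, constant on the collar. Outside the collar this path meets $\Delta$ in finitely many transverse intersections with $\Delta^1$. A transverse germ through a given point of $\Delta^1$ is determined up to deformation by its sign. Both signs are realized by the $1$-jets of a family of maps passing through a Morse singularity, by reversing time if necessary. So we can modify the path near these points to lie in $\Gamma''$.

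Finally, take a compact family in $\Gamma''(\bR^4)$ and a complete metric on $Y$. Set
\[f_t(x) = \exp_{f(x)}(t\beta_x(x)), \qquad \alpha_t = df_t+(1-t)\beta,\]
where $\beta$ is moved by parallel transport. This homotopy ends with $\alpha_1 = df_1$, does not change $(f,\alpha)$ at the origin, and is stationary on open sets where $\beta = 0$. By compactness it stays in $\Gamma''$ on a small ball around the origin. Shrinking $\bR^4$ into this ball first, we see that the relative homotopy groups vanish.\end{proof}

\subsection{A finiteness condition} To pass to full and taut maps we will do surgery, and need finitely many moves to suffice.

\begin{definition}A datum has \emph{finite type} if $G$ is finitely generated, $\phi$ is surjective on $\pi_1$, and every full transverse map in $\phi$ becomes taut after attaching tubes along finitely many disjoint admissible cords.\end{definition}

\begin{lemma}\label{lem.finitetype} If $\phi$ contains a taut map, then $\bM$ has finite type.\end{lemma}

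\begin{proof}The first two conditions follow from the existence of a full map. For the third, note that the sphere created by a birth in a full map can be joined to the component containing $c$ by an admissible cord. Call the birth followed by this tube a \emph{finger}. A finger does not change the number of components, the groups $G_f$ and $H_f$, or the homomorphism $f_*$.

Call a transverse map \emph{good} if finitely many births and tubes make it taut. Let $f'$ be obtained from $f$ by one birth or tube. If $f'$ is good then so is $f$. If $f$ is good, then by general position we can perform the moves which make it taut on $f'$ instead. The result is a taut map with one extra tube or birth. In the first case it is taut, and in the second it becomes so by completing the birth to a finger. So $f'$ is good. A generic homotopy consists of homotopies through transverse maps, births, tubes, and their inverses. Hence every transverse map in $\phi$ is good.

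Now let $f$ be full, and choose births and tubes making it taut. Completing each birth to a finger keeps the result taut. Slide the ends of the original cords off the fingers and off the other tubes, so that they become disjoint admissible cords for $f$. The fingers can then be omitted.\end{proof}

Let $M_1$ be obtained from $M$ by removing finitely many balls carrying a map $\hat{q}$, or neighborhoods of finitely many neat arcs carrying a map to $E$. These maps give a boundary condition for $M_1$. If a homotopy class $\phi_1$ on $M_1$ extends by these maps to $\phi$, we say that the resulting datum $\bM_1$ is obtained from $\bM$ by \emph{drilling}.

\begin{lemma}\label{lem.drilling} A map on $M_1$ is full or taut if and only if its extension to $M$ is. Drilling preserves finite type.\end{lemma}

\begin{proof}Use the first resolution in each ball. We then glue back neighborhoods of points and arcs missing the zero set, or balls containing two parallel disks. None of these changes the components of the zero set or the groups $G_f$ and $H_f$. Cords in $M$ can be isotoped into $M_1$.\end{proof}

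\subsection{Parametrized surgery}

\begin{proposition}\label{prop.surgery} If $\bM$ has finite type, then $\cF'' \hookrightarrow \cM''$ and $\cT' \hookrightarrow \cF'$ are weak equivalences.\end{proposition}

\begin{proof}We start with the second inclusion. Let $f_p$, $p \in P$, be a compact family in $\cF'$. We apply Lemma \ref{lem.choices}. An element of $V$ is a smooth family, over a contractible open set, of finite systems of disjoint admissible cords which avoid the singular points and whose tubes make $f_p$ taut. Such a system exists for each $p$ because $\bM$ has finite type. It extends to nearby parameters because $\cT'$ is open in $\cF'$. By general position it can be made disjoint from finitely many other cords, so the cone criterion holds.

For each of the finitely many $v$ so obtained, choose over $\mr{supp}(w_v)$ the paths of maps which attach its tubes. We can take their supports to be disjoint. At time $s \in [0,1]$, run the paths belonging to $v$ up to time $sw_v(p)$. This is a homotopy $f_{p,s}$ in $\cF'$. Up to homotopy through transverse maps, $f_{p,s}^\circ$ is obtained from $f_p^\circ$ by attaching those tubes which are past their singular moment. By Lemma \ref{lem.tubes} it is taut for all $s$ if $f_p$ is taut. It is also taut for $s=1$, since some $w_v(p)$ equals $1$. So the relative homotopy groups vanish.

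The first inclusion is treated in the same way, with systems of births at distinct points in place of cords. The kernel of $G \to \pi_1(Y)$ is generated by conjugates of the meridian, $G_f \to \pi_1(Y)$ is surjective, and $G$ is finitely generated. Hence finitely many births make any map full, and further births keep it full.\end{proof}

\section{The proof of the main theorem} We prove Theorem \ref{thm.maps} by removing first the definite and then the indefinite singularities. Both are handled by the same spectral sequence argument, so we treat the two cases together.
\begin{enumerate}[(A)]
\item Filter the pair $(\Gamma'',\cF'')$ by the number of definite singularities, and set
\[Q_*(\bM) = H_*(\Gamma',\cF').\]
\item Filter the pair $(\Gamma',\cT')$ by the number of singularities, invert $\sigma$ on all homology groups, and set
\[Q_*(\bM) = H_*(\Gamma,\cT)[\sigma^{-1}].\]
\end{enumerate}
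By Lemma \ref{lem.finitetype}, Theorem \ref{thm.maps} follows from case (B) of the next proposition.

\begin{proposition}\label{prop.vanishing} In both cases, $Q_*(\bM) = 0$ for all data $\bM$ of finite type.\end{proposition}

We prove case (A) first, and may assume it in case (B). In each case the filtration gives a spectral sequence with $E^1_{0,q} = Q_q(\bM)$. We argue by induction over $n \geq 0$, assuming from now on that $Q_q$ vanishes for $q<n$ on all data of finite type.

\subsection{The target}

\begin{lemma}\label{lem.target} The spectral sequence converges to zero.\end{lemma}

\begin{proof}In case (A) it converges to $H_*(\Gamma'',\cF'')$, which vanishes by Propositions \ref{prop.hprinciple} and \ref{prop.surgery}. In case (B) it converges to a localization of $H_*(\Gamma',\cT')$. This is isomorphic to $H_*(\Gamma',\cF')$ by Proposition \ref{prop.surgery}, which vanishes by case (A).\end{proof}

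\subsection{The $E^1$-page} Let $\bM_1$ be obtained from $\bM$ by drilling out one ball carrying $\hat{q}$, with $q$ definite in case (A) and indefinite in case (B). Filling the ball with the first or second resolution gives maps
\[r_0,r_1 \colon Q_*(\bM_1) \lra Q_*(\bM).\]

\begin{lemma}\label{lem.e1} We have $E^1_{k,q} = 0$ for $q<n$. The image of $d^1 \colon E^1_{1,n} \to E^1_{0,n}$ is generated by the images of the maps $r_1-r_0$ in degree $n$.\end{lemma}

\begin{proof}Each Morse singularity has a one-parameter universal unfolding, given by adding a constant to $q$ near it. This is available in $\Gamma''$, because $\alpha = df$ near singular points, and it preserves the subspace where $\alpha = df$ everywhere. By adding small constants we can make any family transverse to the stratum with exactly $k$ singularities of the type being counted, and these $k$ constants are normal coordinates to the stratum. So up to homotopy the $k$th step of the filtration attaches a $k$-disk bundle over the $k$th stratum, compatibly for both spaces of the pair; compare Section 5 of \cite{mw}. By the Thom isomorphism, $E^1_{k,q}$ is the $q$th homology of the pair of $k$th strata, twisted by the orientations of this bundle.

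Restricting to the germs at the $k$ singular points maps both strata to the same space of configurations of germs. These maps are fibrations, because Morse singularities are stable. Each component of the base contains a configuration of standard germs $\hat{q}$. By Lemma \ref{lem.drilling}, the pair of fibers over it is equivalent to a disjoint union of pairs defining $Q_*$ for data of finite type, obtained by drilling out $k$ balls. The twisting is trivial on the fibers.

The relative Serre spectral sequence and the inductive hypothesis now show that $E^1_{k,q} = 0$ for $q<n$, and that $E^1_{1,n}$ is generated by the groups $Q_n(\bM_1)$. On these, $d^1$ is the difference of the maps given by the two ends of the normal interval.\end{proof}

\subsection{Finding tethers} To compute $r_1-r_0$ we connect the new boundary sphere of $M_1$ to $c$.

\begin{definition}A \emph{tether} is a neat arc $\gamma \subset M_1$ from a point of $\partial M$ near the base point to the new boundary sphere, together with a germ $b_\gamma$ along $\gamma$ of a map to $\nu \setminus Z$ extending the boundary condition.\end{definition}

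Drilling out a tether gives data $\bM_\gamma$, and gluing it back gives maps $Q_*(\bM_\gamma) \to Q_*(\bM_1)$.

\begin{lemma}\label{lem.tethers} The group $Q_n(\bM_1)$ is generated by the images of the groups $Q_n(\bM_\gamma)$.\end{lemma}

\begin{proof}Let $(\cY,\cX)$ be the pair defining $Q_*(\bM_1)$. For a tuple $\underline{\gamma}$ of disjoint tethers, let $\cY_{\underline{\gamma}}$ be the space of elements of $\cY$ with no singular point on the tethers, together with a homotopy from the germ along each $\gamma$ to $(b_\gamma,db_\gamma)$. These homotopies are through sections of $J \setminus \Delta$ and fixed near the ends. Let $\cX_{\underline{\gamma}} \subset \cY_{\underline{\gamma}}$ consist of elements of $\cX$ whose zero set avoids the tethers, together with homotopies through germs of maps to $E$. In both cases restriction to the germs is a fibration. So $(\cY_{\underline{\gamma}},\cX_{\underline{\gamma}})$ is equivalent to the disjoint union of the pairs for the data obtained by drilling out $\underline{\gamma}$.

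A class in $H_n(\cY,\cX)$ is carried by a family over a compact $P$ which lies in $\cX$ near a compact subset $P_0$. We apply Lemma \ref{lem.choices}. An element of $V$ is a tether $\gamma$ and a lift of the family to $\cY_\gamma$ over an open set, lying in $\cX_\gamma$ near $P_0$.

For $p \in P_0$ the map $f_p$ is full. So there is an arc avoiding its zero set whose image is homotopic in $E$, rel endpoints, into $\nu \setminus Z$. For other $p$, the surjectivity of $\pi_1(M_1) \to \pi_1(Y)$ gives such a homotopy in $Y$, which lifts to $J \setminus \Delta$ because $\Delta$ has codimension $5$. In either case the arc can be chosen to avoid the singular points and finitely many other arcs, and the lift extends to nearby parameters. So the cone criterion holds.

The finitely many tethers obtained define a semisimplicial pair, whose simplices are the $(\cY_{\underline{\gamma}},\cX_{\underline{\gamma}})$. Normalizing the $w_v$ to sum to one lifts our family to its realization. In case (B), take $\sigma$ supported away from these tethers, so that it acts on the semisimplicial pair. By Lemma \ref{lem.drilling} and the inductive hypothesis, the spectral sequence of this realization vanishes below the $n$th row. So its homology in degree $n$ comes from the $0$-simplices.\end{proof}

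\subsection{The $d^1$-differential}

\begin{lemma}\label{lem.d1} On $Q_n(\bM_1)$ we have $r_1 = r_0$ in case (A), and $r_1 = \sigma r_0$ in case (B).\end{lemma}

\begin{proof}The second resolution is obtained from the first by a birth or a tube in the middle of the ball. Moving this into a collar of the boundary sphere gives $r_1 = r_0 \theta$. In case (A), $\theta$ is a birth in this collar whose path lies in $\nu \setminus Z$. In case (B), $\theta = \tau_a$ for an admissible arc $a$ joining the two circles $c'$ and $c''$ of the zero set in the sphere. We can take the support of $\theta$ away from the end of any given tether. By Lemma \ref{lem.tethers} it therefore suffices to compute $\theta$ on $Q_n(\bM_\gamma)$. In $\partial M_\gamma$ there is a path from $c$ to the sphere, parallel to the tether, whose interior maps to $\nu \setminus Z$.

In case (A), move the birth along this path until it is next to $c$. There the map on the collar can be deformed to $\hat{u}$ with $u = x_3$, and the birth adds a small sphere to the zero set of $u$. This is undone by a compactly supported path of functions with a single indefinite singularity: join the sphere to the plane by a tube, and flatten the result. So $\theta$ is homotopic to the identity of $(\Gamma',\cF')$.

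In case (B), the path gives an admissible arc from $c$ to $c'$, so $\sigma_{c'} = \sigma$ on $Q_n(\bM_\gamma)$ by Proposition \ref{prop.tube}. In particular $\sigma_{c'}$ is invertible on this group. The same proposition, applied to $c'$ and $a$, then gives $\tau_a = \sigma_{c'} = \sigma$.\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Proposition \ref{prop.vanishing}] By Lemma \ref{lem.e1}, the only differential which can hit $E^1_{0,n} = Q_n(\bM)$ is $d^1$. By Lemma \ref{lem.target} it is surjective. In case (A) it is zero by Lemma \ref{lem.d1}, so $Q_n(\bM) = 0$.

In case (B), Lemma \ref{lem.d1} shows that $\sigma-1$ is surjective on $Q_n(\bM)$. This group is a direct sum indexed by the values of the function $\chi$ of Lemma \ref{lem.components}, and $\sigma$ is an automorphism lowering $\chi$ by $2$. Hence each summand injects into the cokernel of $\sigma-1$, and so $Q_n(\bM) = 0$.\end{proof}

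This proves Theorem \ref{thm.maps}, and with it Theorem \ref{thm.main}.

\section{Applications}\label{sec.applications} It remains to deduce Corollaries \ref{cor.all} and \ref{cor.exotic}. In this section $\Pi$ is the peripheral system of $\Sigma$.

\subsection{Surfaces without additional structure}

\begin{proof}[Proof of Corollary \ref{cor.all}] Let $\tilde{\cE}_g$ be the space of surfaces in $\cE(X)_{\sigma^g\Sigma}$ with an isomorphism from their peripheral system to $\Pi$, such that the classifying map is homotopic rel $B$ to that of $\Sigma$. This is a principal $A$-covering of $\cE(X)_{\sigma^g\Sigma}$. By Lemma \ref{lem.components}, a path component of $\Gamma_\Pi(X)$ over this homotopy class is determined by $\chi$. So scanning sends $\tilde{\cE}_g$ to $\Gamma_\Pi(X)_{\sigma^g\Sigma}$, and $A$ preserves this component. By the two parts of Theorem \ref{thm.main},
\[\hocolim_g \tilde{\cE}_g \lra \hocolim_g \Gamma_\Pi(X)_{\sigma^g\Sigma} \simeq \Gamma_\Pi(X)_\Sigma\]
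is a homology equivalence. It is $A$-equivariant, because stabilization only involves the orbit of the base point of $BH$. Now take homotopy orbits.\end{proof}

\subsection{Exotic surfaces}

\begin{proof}[Proof of Corollary \ref{cor.exotic}] Let $h \colon (X,\Sigma) \to (X',\Sigma')$ be a homeomorphism preserving both orientations. Normal bundles of surfaces in topological $4$-manifolds are unique up to ambient isotopy, by Section 9.3 of \cite{fq}. So after an isotopy of homeomorphisms of pairs, $h$ is an $S^1$-equivariant bundle map on tubular neighborhoods and preserves the base point. Use $h$ to identify the two peripheral systems. The proof of Lemma \ref{lem.classifying} shows that the classifying maps $\kappa$ and $\kappa' \circ h$ are homotopic as based maps.

Oriented rank $4$ bundles over $X$ are determined by $w_2$, $e$ and $p_1$ \cite{dw}, and for the tangent bundle these are invariants of the oriented homotopy type. So $h^*TX' \cong TX$. This gives an $\mr{Aut}(\Pi)$-equivariant equivalence $\Gamma_\Pi(X') \simeq \Gamma_\Pi(X)$ taking the components over $\kappa'$ to those over $\kappa$. By Lemma \ref{lem.components}, any two components over $\kappa$ are related by a power of $\sigma$. The first claim now follows from Corollary \ref{cor.all}.

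For the second claim, $X' = X$ and $h$ is isotopic to the identity. Change $\Sigma'$ by the smooth isotopy which drags $B$ backwards along the loop traced by the base point. Then $h$ is homotopic to the identity as a based map. Hence $\kappa$ and $\kappa'$ are homotopic as based maps, and therefore rel $B$. Theorem \ref{thm.main}(ii) gives a smooth isotopy from $\sigma^g\Sigma$ to $\sigma^{g'}\Sigma'$, and $g = g'$ because $\Sigma$ and $\Sigma'$ have the same genus.\end{proof}

\end{document}
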